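\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[round]{natbib}
\usepackage[a4paper,margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

\title{On the convergence of PINNs and monotone schemes\\ to viscosity solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The relevant solution of a fully nonlinear partial differential equation is its viscosity solution. This function is usually not differentiable, and a small residual does not single it out. We show that physics-informed neural networks (PINNs) can nevertheless be made to converge to it. Two networks are trained, one as a subsolution and one as a supersolution, with a ridge penalty and a one-sided Sobolev penalty. They converge uniformly for first- and second-order equations, without convexity, uniform ellipticity, smoothness of the solution, or a monotone discretization. The proof is quantitative, and it also addresses the long-standing problem of error bounds for degenerate second-order Isaacs equations. For periodic equations with a $\vartheta$-H\"older solution, every stable and consistent monotone scheme with stencil radius $h$ has error $O(|\log h|^{-\vartheta/(3d+4)})$ in dimension $d$. In the plane, the error is bounded by a power of $h$.
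\end{abstract}

\section{Introduction}

\paragraph{Viscosity solutions}
Optimal control, differential games and front propagation lead to equations of the form $F(x,u,Du,D^2u)=0$. In general these equations have no classical solution and many almost-everywhere solutions. The theory of viscosity solutions selects the right one \citep{CIL}. Its numerical side rests on the theorem of \citet{BS}, by which monotone, stable and consistent schemes converge. PINNs \citep{raissi} follow another route: they minimize the residual of the equation over a class of smooth functions, and have no monotonicity.

\paragraph{Two open questions}
The first question is whether residual minimization can be proved to converge to the viscosity solution of a general equation, one that is degenerate and neither convex nor concave. The second concerns the main examples of such equations, the Isaacs equations of stochastic differential games. For these, monotone schemes have been known to converge since 1991, but obtaining an error bound has remained a recognized open problem. We refer to \citet{NSZ} for a survey of the field and to \citet{BCJ} for a discussion of the second question.

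\paragraph{Related work and contributions}
Convergence results for methods that are not monotone rely on additional structure. \citet{LT} and \citet{GP} treat convex first-order equations, by combining an $L^1$ residual with a one-sided control of second derivatives. These works are the closest ancestors of our penalty. \citet{SS} and \citet{KS} treat uniformly elliptic equations under the Cordes condition, and \citet{GT} use the Alexandrov--Bakelman--Pucci estimate to analyze residual minimization for a class of uniformly elliptic equations. For neural networks, \citet{wang} show that the $L^2$ residual can be unstable for Bellman equations, and \citet{ETM} recover the viscosity solution by placing a monotone scheme inside the loss.

Error bounds for monotone schemes are known for first-order equations \citep{CL} and for convex second-order equations \citep{K00,BJ}. For nonconvex second-order equations, they are known under uniform ellipticity \citep{CS,turanova,K15}, in dimension one \citep{J04}, and for special structures such as obstacle problems \citep{J06}. To our knowledge, no error bound is available for a general degenerate Isaacs equation in any dimension $d\geqslant2$.

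Our starting point is the idea of \citet{DBB} that PINNs need two regularizations with distinct roles. A ridge penalty bounds the derivatives of the network, and thereby turns a small empirical risk into a small theoretical risk. A vanishing Sobolev penalty then turns a small theoretical risk into strong convergence. Their second step concerns linear equations with regular solutions. We keep this two-level design, but penalize only one sign of the Hessian, and let the two signs act on two networks, in the spirit of Perron's method. This answers the first question (Theorem \ref{thm:pinn}).

The one-sided bound also gives an $H^2$ estimate, from which we extract a scale where the solution is almost quadratic around most points. Inserted in the comparison strategy of \citet{CS}, this fact replaces their regularity theory, which requires uniform ellipticity. We obtain an error bound for monotone schemes in all dimensions (Theorem \ref{thm:log}). The bound is logarithmic. We improve it to an algebraic one in the plane (Theorem \ref{thm:plane}), but we do not know whether an algebraic bound holds for $d\geqslant3$.

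\paragraph{Overview}
Section \ref{sec:frame} sets up the problem, and Section \ref{sec:wrong} recalls why the usual risk fails. Section \ref{sec:pinn} introduces two-sided PINNs and establishes their convergence. Section \ref{sec:schemes} is devoted to monotone schemes. The proofs are gathered in the Appendix.

\section{The framework}\label{sec:frame}

\paragraph{Notation}
Functions on $\T^d=\R^d/\mathbb Z^d$ are identified with periodic functions on $\R^d$, and integrals are over $\T^d$ unless stated otherwise. For a symmetric matrix $X$, $|X|$ is the Frobenius norm and $X_\pm\geqslant0$ are the positive and negative parts. The same notation is used for real numbers. The closed ball of center $x$ and radius $r$ is $B_r(x)$. We write $F[v](x)=F(x,v(x),Dv(x),D^2v(x))$. The letters $c$ and $C$, and the symbol $\lesssim$, refer to positive constants that may depend on the dimension, the equation and its solution, but not on the discretization parameters.

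\paragraph{The equation}
Let $\Omega\subseteq\T^d$ be open and let $g:\T^d\to\R$ be Lipschitz. We consider
\begin{equation}\label{eq:pde}
F[u]=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\Omega^c=\T^d\setminus\Omega .
\end{equation}
The choice $\Omega=\T^d$ gives the periodic problem. After rescaling, \eqref{eq:pde} also contains the Dirichlet problem on a bounded domain. We make three assumptions on $F$.
\begin{itemize}
\item[(A1)] $F(x,t,p,X)-F(x,s,p,Y)\geqslant t-s$ whenever $t\geqslant s$ and $X\leqslant Y$.
\item[(A2)] For every $R>0$, there is a modulus of continuity $\omega_R$ such that
\[
F\Big(y,t,\frac{x-y}\eps,Y\Big)-F\Big(x,t,\frac{x-y}\eps,X\Big)\leqslant\omega_R\Big(\frac{|x-y|^2}\eps+|x-y|\Big)
\]
whenever $|t|\leqslant R$, $\eps>0$, and, for all $\zeta,\zeta'\in\R^d$,
\begin{equation}\label{eq:matrix}
-\frac3\eps(|\zeta|^2+|\zeta'|^2)\leqslant X\zeta\cdot\zeta-Y\zeta'\cdot\zeta'\leqslant\frac3\eps|\zeta-\zeta'|^2 .
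\end{equation}
\item[(A3)] There is an integer $m\geqslant1$ such that, for all $R\geqslant1$, $F$ is $CR^m$-Lipschitz on the set $\{|t|+|p|+|X|\leqslant R\}$.
\end{itemize}
Conditions (A1) and (A2) are the standard hypotheses of the comparison principle \citep[Theorem 3.3]{CIL}. We assume that \eqref{eq:pde} has a viscosity solution $u\in C(\T^d)$, which is then unique. Existence is automatic when $\Omega=\T^d$.

\begin{ex}[Isaacs equations]\label{ex:isaacs}
Let
\[
F(x,t,p,X)=\sup_\alpha\inf_\beta\big\{-\tr\big(\sigma^{\alpha\beta}(x)\sigma^{\alpha\beta}(x)^\top X\big)-b^{\alpha\beta}(x)\cdot p+c^{\alpha\beta}(x)t-f^{\alpha\beta}(x)\big\},
\]
where the coefficients are bounded and Lipschitz, uniformly in $(\alpha,\beta)$, and $c^{\alpha\beta}\geqslant1$. The matrices $\sigma^{\alpha\beta}$ may be singular or zero. Then (A1)--(A3) hold with $m=1$ and $\omega_R$ linear. If $\Omega=\T^d$, the solution is $\vartheta$-H\"older for some $\vartheta\in(0,1]$, and it is Lipschitz when $\inf c^{\alpha\beta}$ is large enough \citep{JK}.
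\end{ex}

\paragraph{The class of neural networks}
Let $\Phi(x)=(\cos2\pi x_i,\sin2\pi x_i)_{1\leqslant i\leqslant d}\in\R^{2d}$. A network of width $D$ is a function
\[
v_\theta(x)=c_0+\sum_{j=1}^Dc_j\tanh(a_j\cdot\Phi(x)+b_j),
\]
and $\|\theta\|_2$ is the Euclidean norm of the vector $\theta$ of all its weights. Direct differentiation and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:ridge}
\|v_\theta\|_{C^3}\leqslant C(1+\|\theta\|_2)^4,
\end{equation}
with $C$ independent of $D$. This is a shallow version of \citet[Proposition 4.2]{DBB}.

\section{PINNs can select the wrong solution}\label{sec:wrong}

The following two examples are classical. They show that the difficulty persists when the residual is integrated exactly, so that a ridge penalty cannot remove it.

\begin{ex}[A spurious limit]\label{ex:spurious}
Take $\Omega=\T^1$ and $F[v]=v+(v')^2-1$, so that $u=1$. The periodic function equal to $1-x^2/4$ on $[-1/2,1/2]$ solves the equation away from one kink. By dominated convergence, its mollifications $v_p$ satisfy $\int F[v_p]^2\to0$, although they do not converge to $u$. By Lemma \ref{lem:net}, the $v_p$ may be replaced by networks.
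\end{ex}

\begin{ex}[The square forgets the sign]
On $(-1,1)$, with zero boundary values, the equations $(v')^2-1=0$ and $1-(v')^2=0$ have the same squared residual. Their viscosity solutions are $1-|x|$ and $|x|-1$. Hence no estimator built from the squared residual and a Sobolev norm can converge for both.
\end{ex}

Thus the risk has to see the sign of $F$. It must also distinguish convex kinks, which are harmless for subsolutions, from concave kinks, which are harmless for supersolutions.

\section{Strong convergence of two-sided PINNs}\label{sec:pinn}

\subsection{One-sided Sobolev regularization}

All the weights in the risk are powers of one parameter $\rho\in(0,1)$. Let $\chi=\min\{1,(\dist(\cdot,\Omega^c)/\rho-1)_+\}$, with $\chi=1$ if $\Omega=\T^d$, and define the one-sided residuals
\[
\Res_\pm[v]=\chi\,(F[v])_\pm^2+(1-\chi)\,(v-g)_\pm^2 .
\]

\begin{defi}[Two-sided risk]
Let $A=(4m+6)d+4$. For $v,w\in C^2(\T^d)$, set
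\[
\ell_\rho[v,w]=\rho^{-A}\big(\Res_+[v]+\Res_-[w]\big)+\rho^{4d+1}\big(|(D^2v)_-|^{2d}+|(D^2w)_+|^{2d}\big).
\]
The theoretical risk is $\mathscr R_\rho(v,w)=\|v-w\|_\infty+\int\ell_\rho[v,w]$.
\end{defi}

The three terms ask that $v$ and $w$ be close, that they be a subsolution and a supersolution, and that $v$ have no sharp concave kink and $w$ no sharp convex kink. By Example \ref{ex:spurious}, the last term cannot be dropped.

Errors are measured by a nondecreasing function $\Xi$, defined in \eqref{eq:Xi} from the moduli of continuity of $u$ and $F$. It satisfies $\Xi(\rho)\geqslant\rho$ and $\Xi(\rho)\to0$ as $\rho\to0$. If $u$ is $\vartheta$-H\"older and $\omega_R$ is linear, then $\Xi(\rho)\lesssim\rho^\vartheta$.

\begin{thm}[A small risk brackets the solution]\label{thm:bracket}
Assume (A1)--(A3). For all $\rho$ small enough and all $v,w\in C^2(\T^d)$ such that $\mathscr R_\rho(v,w)\leqslant1$,
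\[
v-C\,\Xi(\rho)\leqslant u\leqslant w+C\,\Xi(\rho)\quad\text{on }\T^d .
\]
In particular, $\max(\|v-u\|_\infty,\|w-u\|_\infty)\leqslant\mathscr R_\rho(v,w)+C\,\Xi(\rho)$.
\end{thm}

This is an a posteriori bound, valid however $v$ and $w$ were obtained. It remains to see that smooth functions can make the risk small. This is delicate, because the residual has a large weight and mollification does not preserve subsolutions of a nonconvex equation.

\begin{prop}[Smooth pairs with small risk]\label{prop:smooth}
Assume (A1)--(A3). There is $B>0$, depending only on $d$ and $m$, with the following property. For all $\rho$ small enough, there are $v,w\in C^\infty(\T^d)$ such that $\mathscr R_\rho(v,w)\leqslant C\,\Xi(\rho)$,
\[
\|v\|_{C^2}+\|w\|_{C^2}\leqslant C\rho^{-B},\quad\text{and}\quad\|v\|_{C^k}+\|w\|_{C^k}\leqslant\exp(C_k\rho^{-B})\ \text{ for all }k .
\]
\end{prop}

\subsection{Ridge regularization and convergence}

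Let $x_1,\dots,x_n\in\T^d$ be collocation points such that
\begin{equation}\label{eq:points}
\Big|\frac1n\sum_{i=1}^nf(x_i)-\int f\Big|\leqslant n^{-1/(d+3)}\quad\text{for every $1$-Lipschitz function }f .
\end{equation}
For large $n$, this holds for regular grids. It also holds almost surely for i.i.d.\ uniform points. Indeed, a partition into cubes of side $n^{-1/(d+2)}$ bounds the expected supremum by $Cn^{-1/(d+2)}$, and McDiarmid's inequality and the Borel--Cantelli lemma apply.

\begin{defi}[Two-sided ridge PINNs]
For two networks of width $D$, with parameters $\theta$ and $\theta'$, the empirical risk is
\[
R_n(\theta,\theta')=\max_{1\leqslant i\leqslant n}|v_\theta(x_i)-v_{\theta'}(x_i)|+\frac1n\sum_{i=1}^n\ell_\rho[v_\theta,v_{\theta'}](x_i)+\lambda_{(\mathrm{ridge})}\big(\|\theta\|_2^2+\|\theta'\|_2^2\big).
\]
\end{defi}

\begin{thm}[Convergence to the viscosity solution]\label{thm:pinn}
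Assume (A1)--(A3) and \eqref{eq:points}. Take $D\geqslant n$, $\rho=(\log n)^{-a}$ with $0<a\leqslant1/(2B)$, and
\[
\lambda_{(\mathrm{ridge})}=n^{-\kappa},\qquad\kappa=\frac1{8(m+d+1)(d+1)(d+3)} .
\]
Then, for all $n$ large enough, every $(\hat\theta,\hat\theta')$ such that $R_n(\hat\theta,\hat\theta')\leqslant\inf R_n+\rho$ satisfies
\[
\|v_{\hat\theta}-u\|_\infty+\|v_{\hat\theta'}-u\|_\infty\leqslant C\,\Xi\big((\log n)^{-a}\big)\xrightarrow[n\to\infty]{}0 .
\]
For an Isaacs equation with a $\vartheta$-H\"older solution, the error is $O((\log n)^{-a\vartheta})$.
\end{thm}

\paragraph{Practical considerations}
The risk $R_n$ only uses derivatives of order at most two at the collocation points, and the hyperparameters depend only on $n$, $d$ and $m$. The architecture enters the proof through a polynomial bound such as \eqref{eq:ridge} and through Lemma \ref{lem:net}, so other classes with these two properties can be used after adjusting $\kappa$. The exponents are conservative. The theorem concerns approximate global minimizers and makes no claim about the optimization algorithm.

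\section{Error bounds for monotone schemes}\label{sec:schemes}

In this section, $\Omega=\T^d$, $F$ is the Isaacs operator of Example \ref{ex:isaacs}, and $u$ is $\vartheta$-H\"older with $\vartheta\in(0,1]$.

\begin{defi}[Monotone scheme]\label{defi:scheme}
Let $\GG\subseteq\R^d$ be a nonempty closed periodic set, and let $h,\gamma,L>0$. A scheme of radius $h$ is a map $S(y,t,\varphi)$, where $y\in\GG$, $t\in\R$, and $\varphi$ is a continuous function on $\GG\cap B_h(y)$, with the following properties.
\begin{itemize}
\item[$(i)$] Monotonicity: $S(y,t,\varphi)\geqslant S(y,t,\varphi')$ whenever $\varphi\leqslant\varphi'$.
\item[$(ii)$] Consistency: for every quadratic polynomial $Q$,
\[
|S(y,Q(y),Q)-F[Q](y)|\leqslant Lh^\gamma\big(1+|Q(y)|+|DQ(y)|+|D^2Q|\big).
\]
\item[$(iii)$] Stability: there is a continuous periodic $u_h:\GG\to[-L,L]$ such that $S(y,u_h(y),u_h)=0$ for all $y\in\GG$.
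\end{itemize}
\end{defi}

These are the hypotheses of \citet{BS}, with a rate in the consistency condition. No regularity estimate on $u_h$ is required.

\begin{ex}[Semi-Lagrangian schemes]
Let $\sigma_j$ denote the columns of $\sigma^{\alpha\beta}(y)$, and let $b=b^{\alpha\beta}(y)$. Replace the second- and first-order terms of $F$ by
\[
k^{-2}\sum_j\big(\varphi(y+k\sigma_j)-2t+\varphi(y-k\sigma_j)\big)\quad\text{and}\quad k^{-2}\big(\varphi(y+k^2b)-t\big),
\]
where $\varphi$ is interpolated multilinearly on a grid of mesh $k^2$. This defines a scheme with $h=Ck$ and $\gamma=2$, for every Isaacs operator \citep[see][]{DJ}.
\end{ex}

\begin{thm}[Error bound in all dimensions]\label{thm:log}
Let $d\geqslant1$. For all $h$ small enough and every scheme as in Definition \ref{defi:scheme},
\[
\max_\GG|u-u_h|\leqslant C\,|\log h|^{-\vartheta/(3d+4)} .
\]
\end{thm}

The constant and the threshold on $h$ depend only on $d$, $L$, $\gamma$, $\vartheta$, the H\"older norm of $u$, and the bounds on the coefficients. The logarithm comes from Lemma \ref{lem:flat}, which has to search through $N$ dyadic scales to gain a power of $1/N$. In the plane, a vanishing viscosity provides a better Sobolev estimate, and the search is unnecessary.

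\begin{thm}[Algebraic error bound in the plane]\label{thm:plane}
Let $d=2$. For all $h$ small enough and every scheme as in Definition \ref{defi:scheme},
\[
\max_\GG|u-u_h|\leqslant C\,h^{\vartheta\min(1/30,\,\gamma/2)} .
\]
\end{thm}

The exponent involves no ellipticity ratio, in contrast with the bounds of \citet{CS}, \citet{turanova} and \citet{K15}. We do not claim that either theorem is sharp.

\section{Conclusion}
Residual minimization converges to viscosity solutions once the residual and the Sobolev penalty are made one-sided and a ridge penalty controls the quadrature. The same estimates give error bounds for monotone schemes applied to degenerate Isaacs equations. The main question left open is whether the logarithmic bound of Theorem \ref{thm:log} can be made algebraic when $d\geqslant3$. Time-dependent problems, and boundary conditions in Section \ref{sec:schemes}, also remain to be treated.

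\appendix

\section{Some reminders on viscosity solutions}\label{app:reminders}

\paragraph{Definitions}
A function $\varphi$ touches $f$ from above (resp., below) at $x$ if $f-\varphi$ has a local maximum (resp., minimum) at $x$. A continuous $u$ is a viscosity subsolution if $F(x,u(x),D\varphi(x),D^2\varphi(x))\leqslant0$ whenever $\varphi\in C^2$ touches $u$ from above at $x\in\Omega$. Supersolutions are defined symmetrically, and a solution is both.

A function $f$ is $K$-semiconvex if $f+K|\cdot|^2/2$ is convex, and $K$-semiconcave if $-f$ is $K$-semiconvex. Such a function is twice differentiable almost everywhere, by Alexandrov's theorem. If it is periodic, it is $CK$-Lipschitz. For $f\in C(\T^d)$, the convolutions
\[
f^\eps(x)=\max_{y\in\R^d}\Big\{f(y)-\frac{|x-y|^2}{2\eps}\Big\},\qquad f_\eps(x)=\min_{y\in\R^d}\Big\{f(y)+\frac{|x-y|^2}{2\eps}\Big\}
\]
are $\eps^{-1}$-semiconvex and $\eps^{-1}$-semiconcave, respectively. Moreover, $f_\eps\leqslant f\leqslant f^\eps$ and $(f^\eps)^\tau=f^{\eps+\tau}$.

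\paragraph{The theorem on sums}
Let $f_1,f_2$ be continuous, and suppose that $f_1(x)-f_2(y)-|x-y|^2/(2\eps)$ has a local maximum at $(\bar x,\bar y)$. Put $p=(\bar x-\bar y)/\eps$. Then there are $X,Y$ satisfying \eqref{eq:matrix} such that $(p,X)$ is in the closed superjet of $f_1$ at $\bar x$ and $(p,Y)$ is in the closed subjet of $f_2$ at $\bar y$ \citep[Theorem 3.2]{CIL}. The viscosity inequalities hold on closed jets.

\paragraph{Regularity in the plane}
If $d=2$, $\nu>0$, and $F$ is an Isaacs operator, the periodic viscosity solution of $F[U]=\nu\Delta U$ is of class $C^2$. This follows from the $C^{1,\alpha}$ estimate of \citet{swiech}, the planar $C^{2,\alpha}$ estimate for uniformly elliptic equations with constant coefficients (\citealp{nirenberg}; \citealp[Chapter 4]{FR}), and the perturbation theorem of \citet[Theorem 8.1]{CC}. We use this fact only qualitatively.

\paragraph{Symmetry}
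Changing $(u,g,F)$ into $(-u,-g,-F(x,-t,-p,-X))$ preserves (A1)--(A3) and exchanges subsolutions and supersolutions. It turns a sup-inf operator into an inf-sup operator, for which all the arguments below are identical. We therefore prove two-sided statements on one side only.

\section{Some useful lemmas}\label{app:lemmas}

The first three lemmas are variants of standard facts, which go back to \citet{jensen} and \citet{LL}; see also \citet{savin}.

\begin{lem}[Convolutions of the solution]\label{lem:conv}
There is a nondecreasing function $e$, with $e(\eps)\to0$ as $\eps\to0$, such that the following holds for $\eps\in(0,1]$. One has $\|u^\eps-u_\eps\|_\infty\leqslant e(\eps)$. Moreover, let $\dist(x,\Omega^c)>2(\eps\|u\|_\infty)^{1/2}$ and $\varphi\in C^2$.
\begin{itemize}
\item[$(i)$] If $\varphi$ touches $u^\eps$ from above at $x$, there is $Y\leqslant D^2\varphi(x)$ such that $|Y|+|D\varphi(x)|\lesssim1/\eps$ and $F(x,u^\eps(x),D\varphi(x),Y)\leqslant e(\eps)$.
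\item[$(ii)$] If $\varphi$ touches $u_\eps$ from below at $x$, there is $X\geqslant D^2\varphi(x)$ such that $|X|+|D\varphi(x)|\lesssim1/\eps$ and $F(x,u_\eps(x),D\varphi(x),X)\geqslant-e(\eps)$.
\end{itemize}
If $u$ is $\vartheta$-H\"older and $\omega_R$ is linear, one can take $e(\eps)=C\eps^{\vartheta/(2-\vartheta)}$.
\end{lem}

\begin{proof}
Let $y$ attain the maximum in $u^\eps(x)$. Then $|x-y|^2/(2\eps)\leqslant u(y)-u(x)$. Hence $|x-y|\leqslant2(\eps\|u\|_\infty)^{1/2}$. By uniform continuity, $|x-y|^2/\eps$ and $u^\eps(x)-u(x)$ tend to $0$ uniformly in $x$. In the H\"older case, these two quantities and $|x-y|$ are $O(\eps^{\vartheta/(2-\vartheta)})$.

In case $(i)$, $y\in\Omega$, and $u(y')-\varphi(x')-|y'-x'|^2/(2\eps)$ has a local maximum at $(y',x')=(y,x)$. The theorem on sums gives $X,Y$ satisfying \eqref{eq:matrix}, with $p=(y-x)/\eps=D\varphi(x)$, $Y\leqslant D^2\varphi(x)$, and $F(y,u(y),p,X)\leqslant0$. Since $u^\eps(x)\leqslant u(y)$, (A1) and (A2) yield
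\[
F(x,u^\eps(x),p,Y)\leqslant F(x,u(y),p,Y)\leqslant\omega_{\|u\|_\infty}\big(|x-y|^2/\eps+|x-y|\big).
\]
Case $(ii)$ is symmetric.
\end{proof}

We can now define
\begin{equation}\label{eq:Xi}
\Xi(\rho)=\rho+e(\rho^2)+\max_{|x-y|\leqslant2\rho}|u(x)-u(y)| .
\end{equation}
For $z\in C(\T^d)$ and $\delta>0$, the contact set $\Gamma_\delta(z)$ is the closed periodic set of points $x$ that maximize $z-\delta|\cdot-\xi|^2/2$ over $\R^d$ for some $\xi$. We call $\xi$ a vertex of $x$.

\begin{lem}[Sliding paraboloids]\label{lem:slide}
If $x\in\Gamma_\delta(z)$ has vertex $\xi$, then $|x-\xi|\leqslant\sqrt d/2$ and $z(x)\geqslant\max z-d\delta/8$. If $z$ is semiconvex, then $D^2z\leqslant\delta I$ almost everywhere on $\Gamma_\delta(z)$ and
\[
\delta^d\leqslant\int_{\Gamma_\delta(z)}\det(\delta I-D^2z).
\]
\end{lem}

\begin{proof}
For the first two claims, compare $x$ with its lattice translates, and with the maximizer of $z$ nearest to $\xi$.

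Suppose that $f=z+K|\cdot|^2/2$ is convex. At $x\in\Gamma_\delta(z)$, $f$ is differentiable, $\xi=x-Dz(x)/\delta$, and
\[
0\leqslant f(y)-f(x)-Df(x)\cdot(y-x)\leqslant(K+\delta)|y-x|^2/2\quad\text{for all }y .
\]
These bounds imply that $Df$ is $(K+\delta)$-Lipschitz on $\Gamma_\delta(z)$. Thus $x\mapsto\xi$ is a Lipschitz map from $\Gamma_\delta(z)$ onto $\T^d$. Its derivative is $I-D^2z/\delta\geqslant0$ almost everywhere, and the area formula concludes.
\end{proof}

\begin{lem}[Semiconcave envelope]\label{lem:LL}
Let $0<\tau\leqslant\eps$ and $G=(u^{\eps+\tau})_\tau$. Then $u^\eps\leqslant G\leqslant u^{2\eps}$, and $G$ is $C^{1,1}$ with $-I/\eps\leqslant D^2G\leqslant I/\tau$. Every $\tau^{-1}$-semiconcave function $\psi\geqslant u^\eps$ on $\R^d$ satisfies $\psi\geqslant G$. Finally, $|\{G\neq u^\eps\}|\leqslant d\tau/\eps$.
\end{lem}

\begin{proof}
By definition, $G$ is the infimum of the paraboloids with Hessian $I/\tau$ that lie above $u^\eps$. This gives $G\geqslant u^\eps$, the semiconcavity of $G$, and the claim on $\psi$, since $\psi$ is an infimum of such paraboloids. Also $G\leqslant u^{\eps+\tau}\leqslant u^{2\eps}$. Next, $G(x)+|x|^2/(2\eps)$ is the infimum over $y$ of
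\[
\Big[u^{\eps+\tau}(y)+\frac{|y|^2}{2(\eps+\tau)}\Big]+\Big[\frac{|x|^2}{2\eps}+\frac{|x-y|^2}{2\tau}-\frac{|y|^2}{2(\eps+\tau)}\Big].
\]
The first bracket is convex and the second is a nonnegative quadratic form in $(x,y)$, so the infimum is convex. Finally, $G=u^\eps$ on $\Gamma_{1/\tau}(u^\eps)$, whose measure is at least $(1+\tau/\eps)^{-d}\geqslant1-d\tau/\eps$ by Lemma \ref{lem:slide}.
\end{proof}

The next lemma is a form of quantitative differentiation, in the spirit of \citet{dorronsoro}. We write $G_r=e^{r^2\Delta}G$, and denote by $P_x$ the second-order Taylor polynomial of $G_r$ at $x$, minus the constant $r^2\Delta G_r(x)$.

\begin{lem}[A scale at which the function is almost quadratic]\label{lem:flat}
Let $G\in C^{1,1}(\T^d)$ satisfy $-KI\leqslant D^2G\leqslant KI$. Let $\eta\in(0,1)$ and let $N\geqslant1$ be an integer. There are $r\in[2^{-2N},2^{-N}]$ and a set $\mathcal B\subseteq\T^d$ with $|\mathcal B|\leqslant C_d\,\eta^{-(d+4)/2}/N$ such that, for all $x\notin\mathcal B$,
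\[
|G-P_x|\leqslant\eta Kr^2\quad\text{on }B_r(x).
\]
\end{lem}

\begin{proof}
Let $f_1=r^{-2}(G-G_r+r^2\Delta G_r)$ and $f_2=rD^3G_r$. With $s=4\pi^2r^2|k|^2$, their Fourier coefficients are bounded by $C|k|^2|\hat G(k)|$ times $(1-(1+s)e^{-s})/s$ and $s^{1/2}e^{-s}$, respectively. Both factors are $O(\min(s^{1/2},s^{-1}))$, so their squares have a bounded sum over $r\in\{2^{-j}\}$. By Parseval's identity,
\[
\sum_{r\in\{2^{-j}\}}\big(\|f_1\|_{L^2}^2+\|f_2\|_{L^2}^2\big)\lesssim\|D^2G\|_{L^2}^2\lesssim K^2 .
\]
We fix $r=2^{-j}$, with $N<j\leqslant2N$, such that $\|f_1\|_{L^2}^2+\|f_2\|_{L^2}^2\lesssim K^2/N$.

Since $G=G_r-r^2\Delta G_r+r^2f_1$, Taylor's formula gives
\[
\max_{B_r(x)}|G-P_x|\lesssim r^2\max_{B_r(x)}(|f_1|+|f_2|).
\]
Let $\mathcal B$ be the set of $x$ where the conclusion fails. For $x\in\mathcal B$, some scalar component $f$ of $(f_1,f_2)$ satisfies $|f(y)|\geqslant c\eta K$ at a point $y\in B_r(x)$. The heat kernel bounds give $|D^2f|\lesssim K/r^2$. Therefore $|f|\geqslant c\eta K/2$ on the half of $B_{c'r\sqrt\eta}(y)$ where $Df(y)\cdot(\cdot-y)$ has the sign of $f(y)$. Consequently,
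\[
\int_{B_{2r}(x)}(|f_1|^2+|f_2|^2)\gtrsim\eta^{2+d/2}K^2r^d .
\]
Integrating over $x\in\mathcal B$ gives $|\mathcal B|\,\eta^{2+d/2}K^2r^d\lesssim r^dK^2/N$.
\end{proof}

\begin{lem}[From approximate to exact contact]\label{lem:touch}
Let $f$ and $P$ be continuous, with $f\leqslant P+\delta r^2$ on $B_r(x)$ and $f(x)\geqslant P(x)-\delta r^2$. Then the maximum of $f-P-16\delta|\cdot-x|^2$ over $B_r(x)$ is attained in $B_{r/2}(x)$.
\end{lem}

\begin{proof}
This function is at least $-\delta r^2$ at $x$, and at most $-3\delta r^2$ outside $B_{r/2}(x)$.
\end{proof}

\begin{lem}[Approximation with polynomial weights]\label{lem:net}
Let $k=2d+3$. If $\Lambda\geqslant2$ and $\|f\|_{C^k(\T^d)}\leqslant\Lambda$, there is a network such that $\|v_\theta-f\|_{C^2}\leqslant1/\Lambda$, whose width and norm $\|\theta\|_2$ are at most $\Lambda^{C_d}$.
\end{lem}

\begin{proof}
Using polar coordinates in each plane and a cutoff, write $f=\tilde f\circ\Phi$, where $\tilde f$ is supported in $(-2,2)^{2d}$ and $\|\tilde f\|_{C^k}\lesssim\Lambda$. Truncating its Fourier series on this cube at frequency $J$ produces an error $O(\Lambda/J)$ in $C^2$. We take $J=C\Lambda^2$. There remain $O(J^{2d})$ cosines of affine functions, with amplitudes $O(\Lambda)$.

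It thus suffices to approximate $\cos$ in $C^2([-T,T])$, with $T=O(J)$, to accuracy $\Lambda^{-C}$. Let $\psi$ be supported in $[-T-1,T+1]$ and equal to $\cos$ on $[-T,T]$, with $\|\psi\|_{C^3}\lesssim1$. For $b\geqslant1$, the function
\[
\psi_b(t)=\frac12\int_\R\psi'(s)\tanh(b(t-s))\,ds
\]
is the convolution of $\psi$ with the probability density $\frac b2\tanh'(b\,\cdot)$, so $\|\psi_b-\psi\|_{C^2}\lesssim1/b$. A Riemann sum of step $\iota$ approximates $\psi_b$ in $C^2$ within $O(Tb^3\iota)$. We choose $b$ and $1/\iota$ to be large powers of $\Lambda$. The number of neurons and all the weights are then polynomial in $\Lambda$.
\end{proof}

\section{Proofs of Section \ref{sec:pinn}}

Throughout this section, $\eps=\rho^2/(16(1+\|u\|_\infty))$. Lemma \ref{lem:conv} then applies at every point at distance at least $\rho/2$ from $\Omega^c$, and $e(2\eps)\leqslant\Xi(\rho)$. Since $u=g$ on $\Omega^c$ and $g$ is Lipschitz,
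\begin{equation}\label{eq:layer}
|u-g|\lesssim\Xi(\rho)\quad\text{on }\{\chi<1\}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:bracket}}

Let $\delta=\rho^{2m+1}$, $z=v-u_\eps$, and $\Gamma=\Gamma_\delta(z)$. Since $v-u\leqslant z$, it is enough to rule out $\max z\geqslant C_1\Xi(\rho)$ for a large constant $C_1$. Suppose that this inequality holds. By Lemma \ref{lem:slide}, $z\geqslant C_1\Xi(\rho)/2$ on $\Gamma$.

\paragraph{Step 1: The residual is large on the contact set}
Let $x\in\Gamma$ have vertex $\xi$. Suppose first that $\chi(x)>0$. The function $v-\delta|\cdot-\xi|^2/2$ touches $u_\eps$ from below at $x$. Lemma \ref{lem:conv} gives $X$ such that $D^2v(x)\leqslant X+\delta I$, $|X|+|Dv(x)|\lesssim1/\eps$, and
\[
F\big(x,u_\eps(x),Dv(x)-\delta(x-\xi),X\big)\geqslant-e(\eps).
\]
By (A1) and (A3), and because $\delta\eps^{-m}\lesssim\rho$,
\[
F[v](x)\geqslant z(x)+F(x,u_\eps(x),Dv(x),X+\delta I)\geqslant z(x)-e(\eps)-C\rho\geqslant\rho .
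\]
Suppose next that $\chi(x)<1$. Then \eqref{eq:layer} gives $v(x)-g(x)\geqslant z(x)-C\,\Xi(\rho)\geqslant\rho$. Altogether, $\Res_+[v]\geqslant\rho^2$ on $\Gamma$. Since $\mathscr R_\rho(v,w)\leqslant1$, we obtain $|\Gamma|\leqslant\rho^{A-2}$.

\paragraph{Step 2: The contact set cannot be so small}
The function $z$ is semiconvex, and $D^2z\geqslant D^2v-I/\eps$ almost everywhere. Moreover, $\int|(D^2v)_-|^{2d}\leqslant\rho^{-4d-1}$. By Lemma \ref{lem:slide} and the Cauchy--Schwarz inequality,
\[
\delta^d\leqslant\int_\Gamma\big(\delta+\eps^{-1}+|(D^2v)_-|\big)^d\lesssim\rho^{-2d}|\Gamma|+\rho^{-(4d+1)/2}|\Gamma|^{1/2}\lesssim\rho^{(A-4d-3)/2}=\delta^d\rho^{1/2}.
\]
This is impossible for small $\rho$. Thus $v\leqslant u+C\,\Xi(\rho)$, and the bound on $w$ follows by symmetry. The last assertion of the theorem follows from $\|v-w\|_\infty\leqslant\mathscr R_\rho(v,w)$. \qed

\subsection{Proof of Proposition \ref{prop:smooth}}

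Set
\[
\tau=\rho^{A+4m+7},\qquad K=1/\tau,\qquad\eta=\rho\,\tau^{m+1},\qquad N=\big\lceil\rho^{-A-4m-5}\eta^{-(d+4)/2}\big\rceil .
\]
Then $K\leqslant N\lesssim\rho^{-B}$, with
\[
B=A+4m+5+\frac{d+4}2\big(1+(m+1)(A+4m+7)\big).
\]
Let $G$ be given by Lemma \ref{lem:LL}, and let $r$ and $\mathcal B$ be given by Lemma \ref{lem:flat}. Note that $r\leqslant2^{-N}\leqslant\eta$. The exceptional set $\mathcal E=\mathcal B\cup\{G\neq u^\eps\}$ has measure $O(\rho^{A+4m+5})$.

The function $G_r$ satisfies $-I/\eps\leqslant D^2G_r\leqslant KI$ and $|DG_r|\lesssim1/\eps$. Moreover, $\|G_r-G\|_\infty\lesssim r/\eps$, so that $\|G_r-u\|_\infty\lesssim\Xi(\rho)$. We take $v=G_r-C_2\,\Xi(\rho)$, with $C_2$ large. By \eqref{eq:layer}, $v\leqslant g$ on $\{\chi<1\}$.

Let $x\notin\mathcal E$ satisfy $\chi(x)>0$. We have $u^\eps\leqslant G$, with equality at $x$. By Lemmas \ref{lem:flat} and \ref{lem:touch}, the function $\varphi=P_x+16\eta K|\cdot-x|^2$ touches $u^\eps$ from above at some $x'\in B_{r/2}(x)$. Lemma \ref{lem:conv} and (A1) give
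\[
F(x',u^\eps(x'),D\varphi(x'),D^2\varphi)\leqslant e(\eps).
\]
These arguments are of size $O(K)$. They differ from $(x,G_r(x),DG_r(x),D^2G_r(x))$ by $O(\eta K+rK)=O(\eta K)$. By (A3),
\[
F[G_r](x)\leqslant e(\eps)+C\eta K^{m+1}=e(\eps)+C\rho .
\]
By (A1), $F[v](x)\leqslant0$ if $C_2$ is large enough. Hence $\Res_+[v]=0$ outside $\mathcal E$.

On $\mathcal E$, (A1) and (A3) give $F[v]\leqslant F(x,v,Dv,-I/\eps)\lesssim\eps^{-m-1}$. Therefore
\[
\rho^{-A}\int\Res_+[v]\lesssim\rho^{-A-4m-4}|\mathcal E|\lesssim\rho,\qquad\rho^{4d+1}\int|(D^2v)_-|^{2d}\lesssim\rho^{4d+1}\eps^{-2d}\lesssim\rho .
\]
We construct $w$ symmetrically. Both functions are within $C\,\Xi(\rho)$ of $u$, so $\mathscr R_\rho(v,w)\lesssim\Xi(\rho)$. Finally, $\|v\|_{C^2}\lesssim K$ and $\|v\|_{C^k}\leqslant C_kKr^{2-k}\leqslant C_kK2^{2kN}$ for $k\geqslant2$, and likewise for $w$. \qed

\subsection{Proof of Theorem \ref{thm:pinn}}

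\paragraph{Step 1: Quadrature on the ridge ball}
Suppose that $\|\theta\|_2^2+\|\theta'\|_2^2\leqslant n^\kappa$. By \eqref{eq:ridge}, both networks have $C^3$ norm $O(n^{2\kappa})$. By (A3), and since $\chi$ is $\rho^{-1}$-Lipschitz, the functions $\ell_\rho[v_\theta,v_{\theta'}]$ and $v_\theta-v_{\theta'}$ have Lipschitz constants $O(\rho^{-A-1}n^{4\kappa(m+d+1)})$.

Applying \eqref{eq:points} to the functions $(s-\dist(\cdot,x))_+$ shows that every point of $\T^d$ is within $Cn^{-1/((d+1)(d+3))}$ of a collocation point. By the choice of $\kappa$, for large $n$,
\begin{equation}\label{eq:quad}
\big|R_n(\theta,\theta')-n^{-\kappa}(\|\theta\|_2^2+\|\theta'\|_2^2)-\mathscr R_\rho(v_\theta,v_{\theta'})\big|\lesssim\rho^{-A-1}n^{-1/(2(d+1)(d+3))}\leqslant\rho .
\end{equation}

\paragraph{Step 2: A competitor}
Apply Lemma \ref{lem:net} to the pair $(v,w)$ of Proposition \ref{prop:smooth}, with $\Lambda=\exp(C\rho^{-B})$. Since $\rho^{-B}\leqslant\sqrt{\log n}$, the two networks have width and norm $n^{o(1)}$. After adding zero neurons, they have width $D$.

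The $C^2$ norms of $v$ and $w$ are polynomial in $1/\rho$. By (A3), replacing $v$ and $w$ by the networks changes $\mathscr R_\rho$ by at most $\rho^{-C}/\Lambda\leqslant\rho$. The ridge term is $n^{-\kappa+o(1)}\leqslant\rho$. Thus \eqref{eq:quad} gives $\inf R_n\lesssim\Xi(\rho)$.

\paragraph{Step 3: Conclusion}
For large $n$, we have $R_n(\hat\theta,\hat\theta')\leqslant C\,\Xi(\rho)\leqslant1$, so $\|\hat\theta\|_2^2+\|\hat\theta'\|_2^2\leqslant n^\kappa$. By \eqref{eq:quad}, $\mathscr R_\rho(v_{\hat\theta},v_{\hat\theta'})\leqslant C\,\Xi(\rho)\leqslant1$, and Theorem \ref{thm:bracket} applies. \qed

\section{Proofs of Section \ref{sec:schemes}}

By symmetry, we only bound $u-u_h$ from above. For $\nu\in(0,1)$ to be chosen, put
\[
\delta=\nu^{\vartheta/2},\qquad\eps=\nu/\delta,\qquad W(x)=\min_{y\in\GG}\Big\{u_h(y)+\frac{|x-y|^2}{2\eps}\Big\}.
\]
Then $\nu\leqslant\eps\leqslant\delta\leqslant1$ and $\delta=\eps^{\vartheta/(2-\vartheta)}$, so that $e(\eps)\lesssim\delta$. The function $W$ is periodic and $\eps^{-1}$-semiconcave, and $W\leqslant u_h$ on $\GG$.

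We use two properties of Isaacs operators. First, $F$ is globally Lipschitz in $(t,p,X)$, and $C(1+|t|+|p|+|X|)$-Lipschitz in $x$. Second, the inequality of (A2) holds with a linear $\omega_R$ under the upper bound in \eqref{eq:matrix} alone. To see this, apply that bound to the columns of $\sigma^{\alpha\beta}(x)$ and $\sigma^{\alpha\beta}(y)$.

\subsection{Comparison at one good contact point}

Let $U\in C(\T^d)$, and let $x\in\Gamma_\delta(U-W)$ have vertex $\xi$. We denote by $U^\sharp$ the function $W+\delta|\cdot-\xi|^2/2$, shifted by the constant such that $U^\sharp(x)=U(x)$. Thus $U\leqslant U^\sharp$ on $\R^d$.

\begin{lem}[One good contact point suffices]\label{lem:good}
Assume that $h^\gamma\leqslant\nu$ and that the following conditions hold.
\begin{itemize}
\item[$(i)$] $\|U-u\|_\infty\lesssim\delta$.
\item[$(ii)$] Whenever $\varphi\in C^2$ touches $U$ from above at a point $y$, one has $F(y,U(y),D\varphi(y),D^2\varphi(y))\leqslant C\delta+\nu(\Delta\varphi(y))_+$.
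\item[$(iii)$] There are $x\in\Gamma_\delta(U-W)$, $r\in[3h,\nu]$, and a quadratic polynomial $P$ such that $r|D^2P|\lesssim\delta$ and
\[
U\leqslant P+\delta r^2,\qquad U^\sharp\geqslant P-\delta r^2\qquad\text{on }B_r(x).
\]
\end{itemize}
Then $\max_\GG(u-u_h)\lesssim\delta$.
\end{lem}

\begin{proof}
Let $M=\max(U-W)$. By $(i)$, it suffices to show that $M\lesssim\delta$. We have $U(x)-W(x)\geqslant M-C\delta$ by Lemma \ref{lem:slide}. On $B_r(x)$, the oscillation of $W$ is $O(r/\eps)=O(\delta)$, and that of $U$ is $O(r^\vartheta+\delta)=O(\delta)$. Hence
\begin{equation}\label{eq:osc}
U(x_1)-W(x_2)\geqslant M-C\delta\quad\text{for all }x_1,x_2\in B_r(x).
\end{equation}

\emph{Step 1: Two test functions.} Define
\[
\varphi_+=P+16\delta|\cdot-x|^2,\qquad\varphi_-=P-16\delta|\cdot-x|^2-\delta|\cdot-\xi|^2/2 .
\]
Since $U(x)=U^\sharp(x)$, Lemma \ref{lem:touch} applies to $(U,P)$ and to $(-U^\sharp,-P)$. Thus $\varphi_+$ touches $U$ from above at some $x_+\in B_{r/2}(x)$, and $W-\varphi_-$ attains its minimum over $B_r(x)$ at some $x_-\in B_{r/2}(x)$. With $p=D\varphi_-(x_-)$ and $Z=D^2\varphi_-$,
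\begin{equation}\label{eq:below}
W(x_-+\zeta)\geqslant W(x_-)+p\cdot\zeta+\tfrac12Z\zeta\cdot\zeta\quad\text{for }|\zeta|\leqslant r/2 .
\end{equation}
Let $y\in\GG$ attain the minimum in $W(x_-)$. Comparing \eqref{eq:below} with $W\leqslant u_h(y)+|\cdot-y|^2/(2\eps)$ gives $p=(x_--y)/\eps$ and $Z\leqslant I/\eps$.

Next, $u_h(y)\geqslant W(y)\geqslant U(y)-M$. Together with \eqref{eq:osc}, this yields
\[
\frac{|x_--y|^2}{2\eps}=W(x_-)-u_h(y)\leqslant U(x_-)-U(y)+C\delta\lesssim|x_--y|^\vartheta+\delta .
\]
It follows that $|x_--y|^2/\eps\lesssim\delta$, $|x_--y|\lesssim\delta$, and $|p|\lesssim1/\eps$.

\emph{Step 2: The inequality given by the equation.} We have $D^2\varphi_+=Z+65\delta I$, so $\nu(\Delta\varphi_+)_+\lesssim\nu/\eps=\delta$. Also $|D\varphi_+(x_+)-p|\lesssim\delta$ and $|x_+-x_-|(1+|p|+|Z|)\lesssim\delta$. Put $t=U(x_+)$, which is bounded by $(i)$. Condition $(ii)$ and the Lipschitz bounds on $F$ give
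\begin{equation}\label{eq:sub}
F(x_-,t,p,Z)\leqslant C\delta .
\end{equation}

\emph{Step 3: The inequality given by the scheme.} Let $T=(I-\eps Z/3)^{-1}$ and $Y=ZT$. Since $Z\leqslant I/\eps$, the eigenvalues of $T$ lie in $(0,3/2]$ and $|Y|\lesssim1/\eps$. For every $\zeta'$,
\begin{equation}\label{eq:Y}
Y\zeta'\cdot\zeta'=\max_{\zeta\in\R^d}\Big\{Z\zeta\cdot\zeta-\frac3\eps|\zeta-\zeta'|^2\Big\},
\end{equation}
and the maximum is attained at $\zeta=T\zeta'$. Suppose that $y+\zeta'\in\GG$ and $|\zeta'|\leqslant h\leqslant r/3$, and take $\zeta=T\zeta'$, so that $|\zeta|\leqslant r/2$. The definition of $W$, \eqref{eq:below} and \eqref{eq:Y} give
\begin{align*}
u_h(y+\zeta')&\geqslant W(x_-+\zeta)-\frac{|x_--y+\zeta-\zeta'|^2}{2\eps}\\
&\geqslant u_h(y)+p\cdot\zeta'+\frac12Z\zeta\cdot\zeta-\frac{|\zeta-\zeta'|^2}{2\eps}\geqslant u_h(y)+p\cdot\zeta'+\frac12Y\zeta'\cdot\zeta' .
\end{align*}
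The last expression defines a quadratic polynomial $Q\leqslant u_h$ on $\GG\cap B_h(y)$, with equality at $y$. By monotonicity, $S(y,Q(y),Q)\geqslant0$. By consistency,
\begin{equation}\label{eq:super}
F(y,u_h(y),p,Y)\geqslant-Ch^\gamma/\eps\geqslant-C\delta .
\end{equation}

\emph{Step 4: Conclusion.} By \eqref{eq:Y}, the pair $(Z,Y)$ satisfies the upper bound in \eqref{eq:matrix}. Hence \eqref{eq:sub} and Step 1 give $F(y,t,p,Y)\leqslant C\delta$. Comparing with \eqref{eq:super} through (A1), we obtain $t-u_h(y)\leqslant C\delta$. On the other hand, $t-u_h(y)\geqslant U(x_+)-W(x_-)\geqslant M-C\delta$ by \eqref{eq:osc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:log}}

Let $N=\lfloor\frac12\log_2(1/(3h))\rfloor$ and $\nu=C_3N^{-2/(3d+4)}$, with $C_3$ large. For small $h$, we have $\max(h^\gamma,2^{-N})\leqslant\nu<1$. Take $U=u^\eps$. Conditions $(i)$ and $(ii)$ of Lemma \ref{lem:good} follow from Lemma \ref{lem:conv}. Since $U-W$ is $(2/\eps)$-semiconvex, Lemma \ref{lem:slide} gives
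\[
|\Gamma_\delta(U-W)|\geqslant\Big(\frac\delta{\delta+2/\eps}\Big)^d\geqslant(\nu/3)^d .
\]
Let $G$ be the envelope of Lemma \ref{lem:LL} with $\tau=\eps/2$. Apply Lemma \ref{lem:flat} with $K=2/\eps$ and $\eta=\nu/2$, so that $\eta K=\delta$. We obtain $r\in[3h,\nu]$ and a set $\mathcal B$ such that
\[
|\mathcal B|\leqslant C\nu^{-(d+4)/2}/N=C\,C_3^{-(3d+4)/2}\nu^d<(\nu/3)^d .
\]
Hence there is $x\in\Gamma_\delta(U-W)\setminus\mathcal B$. The associated function $U^\sharp$ is $(2/\eps)$-semiconcave, so $U\leqslant G\leqslant U^\sharp$ by Lemma \ref{lem:LL}. Moreover, $|G-P_x|\leqslant\delta r^2$ on $B_r(x)$ and $r|D^2P_x|\lesssim r/\eps\leqslant\delta$. Condition $(iii)$ therefore holds with $P=P_x$, and
\[
\max_\GG(u-u_h)\lesssim\nu^{\vartheta/2}\lesssim|\log h|^{-\vartheta/(3d+4)} .\qed
\]

\subsection{Proof of Theorem \ref{thm:plane}}

Let $\nu=C_4h^{\min(1/15,\gamma)}$, with $C_4\geqslant3$ large. Let $U\in C^2(\T^2)$ be the solution of $F[U]=\nu\Delta U$ (see Appendix \ref{app:reminders}). The maximum principle gives $\|U\|_\infty\lesssim1$, and condition $(ii)$ of Lemma \ref{lem:good} follows from (A1).

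\paragraph{Step 1: Distance to $u$}
At a maximum point $x$ of $U-u_\eps$, the function $U$ touches $u_\eps$ from below. Thus $D^2U(x)\leqslant I/\eps$, and $F[U](x)=\nu\Delta U(x)\leqslant2\delta$. Lemma \ref{lem:conv} and (A1) give $F(x,u_\eps(x),DU(x),D^2U(x))\geqslant-C\delta$, and then $U(x)-u_\eps(x)\lesssim\delta$. With the symmetric bound, this proves condition $(i)$.

\paragraph{Step 2: A polynomial $H^3$ estimate}
We use a classical planar inequality that goes back to Bernstein. If $\nu I\leqslant E\leqslant CI$ and $X$ is symmetric, then diagonalizing $E$ shows that
\[
\frac{\tr(EX)^2}{\nu^2}\geqslant\frac{\tr(EX)^2}{\det E}\geqslant\frac\nu C|X|^2+2\det X .
\]
Suppose that $z\in C^2(\T^2)$ and $f\in L^2$ are such that, at each point, $|\tr(ED^2z)|\lesssim|f|+|z|+|Dz|$ for some such matrix $E$. Since $\int\det D^2z=0$, we get $\|D^2z\|_{L^2}\lesssim\nu^{-3/2}(\|f\|_{L^2}+\|z\|_{L^2}+\|Dz\|_{L^2})$. The interpolation inequality $\|Dz\|_{L^2}^2\lesssim\|z\|_{L^2}\|D^2z\|_{L^2}$ then yields
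\begin{equation}\label{eq:H2}
\|D^2z\|_{L^2}\lesssim\nu^{-3/2}\|f\|_{L^2}+\nu^{-3}\|z\|_{L^2}.
\end{equation}

For fixed $(x,t,p)$, the difference of the values of $\nu\tr(\cdot)-F(x,t,p,\cdot)$ at $X$ and $X'$ equals $\tr(E(X-X'))$ for some $\nu I\leqslant E\leqslant CI$. This follows from the sup-inf structure and the intermediate value theorem. Taking $X'=0$, we can apply \eqref{eq:H2} to $z=U$ with $f=1$. Thus $\|D^2U\|_{L^2}\lesssim\nu^{-3}$ and $\|DU\|_{L^2}\lesssim\nu^{-3/2}$.

Now let $z=(U(\cdot+y)-U)/|y|$ with $y\neq0$. Subtracting the equations at $x$ and $x+y$, we can apply \eqref{eq:H2} with $f=(1+|DU|+|D^2U|)(\cdot+y)$. This gives $\|D^2z\|_{L^2}\lesssim\nu^{-9/2}$, uniformly in $y$. Therefore $U\in H^3$ and, by Sobolev's inequality,
\[
\|D^2U\|_{L^4}+\|D^3U\|_{L^2}\lesssim\nu^{-9/2}.
\]

\paragraph{Step 3: A good contact point}
Let $\Gamma=\Gamma_\delta(U-W)$. By Lemma \ref{lem:slide},
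\[
\delta^2\leqslant\int_\Gamma\big(\delta+\eps^{-1}+|D^2U|\big)^2\lesssim\nu^{-9}|\Gamma|^{1/2},
\]
so $|\Gamma|\gtrsim\delta^4\nu^{18}$. Let $r=3h\leqslant\nu$. For $x\in\T^2$, let $P$ be the quadratic polynomial such that $U-P$ and its derivatives of order at most two have mean zero on $B_r(x)$. The Poincar\'e and Sobolev inequalities, after rescaling, and H\"older's inequality give
\[
\max_{B_r(x)}|U-P|\lesssim r^2\|D^3U\|_{L^2(B_r(x))},\qquad r|D^2P|\lesssim r^{1/2}\nu^{-9/2}\lesssim\nu^3\leqslant\delta .
\]
By Fubini's theorem and Markov's inequality, the set $\mathcal B$ of points $x$ such that $\max_{B_r(x)}|U-P|>\delta r^2$ has measure $O(h^2\nu^{-9}\delta^{-2})$. Since $\delta^6\geqslant\nu^3$ and $h\leqslant(\nu/C_4)^{15}$,
\[
\frac{|\mathcal B|}{|\Gamma|}\lesssim\frac{h^2}{\delta^6\nu^{27}}\leqslant C_4^{-30}.
\]
For $C_4$ large enough, there is therefore $x\in\Gamma\setminus\mathcal B$. As $U^\sharp\geqslant U$, condition $(iii)$ holds at this point. Lemma \ref{lem:good} gives
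\[
\max_\GG(u-u_h)\lesssim\nu^{\vartheta/2}\lesssim h^{\vartheta\min(1/30,\,\gamma/2)} .\qed
\]

\end{document}
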